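\documentclass[11pt,a4paper]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,top=3cm,bottom=3cm,left=3cm,right=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\db}{\overline{\partial}_b}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremHyp}{Theorem \ref{Hypersurface}}
\newtheorem*{theoremCounter}{Proposition \ref{Counterexample}}
\newtheorem*{theoremMain}{Theorems \ref{EquivariantEmbedding} and \ref{EuclideanEmbedding}}
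\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Embeddings of non-compact CR manifolds]{Embeddings of non-compact strongly pseudoconvex Cauchy-Riemann manifolds with unimodular symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a strongly pseudoconvex CR manifold of hypersurface type and dimension $2n+1 \geq 5$ on which a unimodular Lie group $H$ acts properly with compact quotient.
We show that $X$ has a closed CR embedding into $\C^{2n+2}$ and an equivariant CR embedding into a finite sum of copies of $L^2(H)$.
The action need not be transversal, and $H$ need not be connected, linear or reductive.
Without unimodularity the statement fails in every dimension, even for homogeneous $X$.
We prove the embedding theorem in a form which also covers arbitrary CR codimension.
\end{abstract}

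\maketitle

\section*{Introduction}

The basic result on the global realisation of abstract CR manifolds is due to Boutet de Monvel \cite{Boutet}: a compact strongly pseudoconvex CR manifold of hypersurface type and dimension at least five is a CR submanifold of some $\C^N$.
In dimension three this is false \cite{Rossi}, but it becomes true if there is a transversal CR flow \cite{Lempert}.
Equivariant versions for compact manifolds can be found in \cite{HHL} and, for high codimension, in \cite{FHH} and \cite{HY}.

For non-compact manifolds the theorem is false in all dimensions, and the positive results for abstract CR manifolds that we know of rely on a transversal flow.
Fritsch and Heinzner \cite{FH} assume a proper, cocompact, transversal action of a group $G \rtimes S^1$ with reductive complexification, and use the circle to pass to a positive line bundle on a compact orbifold.
Hsiao, Marinescu and Wang \cite{HMW} study complete CR manifolds with a transversal $\R$-action under curvature bounds.

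We show that for cocompact actions in dimension at least five, transversality is not needed. What matters is the unimodularity of the group.
All our embeddings are closed.

\begin{theoremHyp}
Let $X$ be a connected strongly pseudoconvex CR manifold of hypersurface type and dimension $2n+1 \geq 5$.
Assume that a unimodular Lie group $H$ acts properly on $X$ by CR automorphisms and that $X/H$ is compact.
Then there are an $H$-equivariant CR embedding $X \to L^2(H)^m$ for some $m$ and a CR embedding $X \to \C^{2n+2}$.
\end{theoremHyp}

This applies to all discrete, nilpotent and reductive groups, including non-linear groups such as the universal covering of $SL_2(\R)$.
For trivial $H$ it is the theorem of Boutet de Monvel.
The assumption on $H$ cannot be dropped, even if one only asks for an injective CR map.

\begin{theoremCounter}
For every $n \geq 2$ there is a strongly pseudoconvex CR manifold of hypersurface type and dimension $2n+1$ with a simply transitive CR action of a solvable Lie group whose CR functions do not separate points.
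\end{theoremCounter}

Now let $X$ have CR dimension $n$ and arbitrary CR codimension $d$.
We assume that the orbits of a normal subgroup $G$ of $H$ account for $d-1$ of the transversal directions, and use the notion of strong pseudoconvexity from \cite{FHH} and \cite[Section 2]{FH}.
The definitions are recalled in Section \ref{SectionQuotients}.
Our assumptions are the following.
\begin{enumerate}
\item[(A1)] The Lie group $H$ acts properly on the connected manifold $X$ by CR automorphisms, and $X/H$ is compact.
\item[(A2)] The action of the closed normal subgroup $G$ is transversal of codimension one, and $X$ is strongly pseudoconvex with respect to $G$.
\item[(A3)] There is a representation $\rho \colon H \to GL_k(\R)$ whose restriction to $G$ is injective with closed image.
\item[(A4)] The group $Q := H/G$ is unimodular.
\item[(A5)] Either $n \geq 2$, or $n=1$ and there is $\xi \in \h$, with $\mathrm{Ad}(Q)$-invariant class in $\h/\g$, whose vector field is everywhere transversal to the sum of the complex tangent space and the tangent space of the $G$-orbit.
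\end{enumerate}

\begin{theoremMain}
Assume (A1)--(A5).
Then there are a finite-dimensional $H$-representation $V$ and an $H$-equivariant CR embedding $X \to L^2(Q) \otimes V$.
If $Q$ is compact, its image can be chosen to lie in a finite-dimensional subrepresentation.
Moreover, there is a CR embedding $X \to \C^{2(n+d)}$.
\end{theoremMain}

For $Q = S^1$ we obtain the equivariant CR embedding of \cite{FH}, for manifolds with definite Levi form, without any reductivity assumption.
For $H = G$ and $n \geq 2$ the circle disappears as well: if the action is effective, then $X$ embeds equivariantly into a finite-dimensional representation if and only if $G$ is a closed linear group (Corollary \ref{Linear}).
For compact $G$ acting locally freely, this is the main theorem of \cite{FHH}.

The proof starts from the approximate CR functions of \cite{Boutet}.
In the compact case they are corrected by using that $\db$ has closed range, which is not available here.
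Instead we use that the part of the spectrum of the Kohn Laplacian in $(0,\delta]$ has small von Neumann dimension.
It therefore obstructs the correction only on a subrepresentation of $L^2(Q)$ of small dimension, and such a subrepresentation is almost orthogonal to all functions with support in a fixed compact set.

Von Neumann dimension was brought to the Levi problem by Gromov, Henkin and Shubin \cite{GHS}, who considered coverings of strongly pseudoconvex domains, see also \cite{Brudnyi}.
Perez \cite{Perez1}, \cite{Perez2} extended their approach to free actions of unimodular groups on complex manifolds with boundary and combined it with the qualitative uncertainty principle of \cite{AL}.
He obtains large Bergman spaces under an additional condition on the action, which holds if some orbit is complex tangential at a boundary point \cite{DP}.
Our Lemma \ref{Uncertainty} is a quantitative uncertainty principle in the style of \cite{DS}.
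It lets us prescribe $1$-jets of smooth CR functions at every point, with no ambient complex manifold and no condition on the position of the $H$-orbits.

\section{Quotients}\label{SectionQuotients}

Manifolds and Lie groups are second countable, and CR structures, actions and CR maps are smooth.
Let $X$ be a CR manifold of dimension $(2n,d)$, so that $T^{1,0}X$ has rank $n \geq 1$ and $\dim X = 2n+d$.
We write $D_x := T_xX \cap (T^{1,0}_xX \oplus T^{0,1}_xX)$.
A real covector $\alpha$ which vanishes on $D_x$ has the Levi form $Z \mapsto i\alpha([Z,\overline Z])$ on $T^{1,0}_xX$.
If $G$ acts on $X$, then $\g(x)$ denotes the tangent space of $Gx$ at $x$.

\begin{definition}
A CR action of $G$ is \textbf{transversal of codimension one} if $\dim \g(x) = d-1$ and $\g(x) \cap D_x = 0$ for all $x$.
In this case $X$ is \textbf{strongly pseudoconvex with respect to $G$} if every non-zero covector which vanishes on $D_x \oplus \g(x)$ has definite Levi form.
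\end{definition}

\begin{definition}
A smooth map $\Phi$ from $X$ to a complex Hilbert space is a \textbf{CR embedding} if it is injective and proper and if, for $Z \in \C TX$,
\begin{equation}\label{CRImmersion}
Z\Phi = 0 \iff Z \in T^{0,1}X.
\end{equation}
\end{definition}

Condition (\ref{CRImmersion}) implies that $\Phi$ is an immersion and that the image of $Z$ is of type $(1,0)$ exactly when $Z \in T^{1,0}X$.
So $\Phi$ is a CR isomorphism onto a closed CR submanifold.

For the rest of this section we assume (A1)--(A3).
The group $Q$ acts properly and cocompactly on $Y := X/G$.
For a finite-dimensional complex $H$-representation $V$, let $\E^j(V)$ be the space of smooth $G$-equivariant sections of $\Lambda^j(T^{0,1}X)^* \otimes V$.
The natural action of $H$, which is $(hu)(x) = h \cdot u(h^{-1}x)$ for $j=0$, factors through $Q$ and commutes with $\db \colon \E^j(V) \to \E^{j+1}(V)$.
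We regard supports of elements of $\E^j(V)$ as subsets of $Y$ and write $\E^j_c(V)$ for the elements with compact support.

Let $p \in X$ and $K = G_p$.
By \cite{Palais} there is a slice $S$ at $p$, which we identify with a ball around $0$ in an orthogonal $K$-representation.
Since all $G$-orbits have the same dimension, the identity component $K^0$ acts trivially on $S$.
Hence the finite group $\Gamma := K/K^0$ acts on $S$ and on the space $V^{K^0}$ of $K^0$-fixed vectors.
For $s \in S$ let $\pi \colon T_sX \to T_sS$ be the projection along $\g(s)$.

\begin{lemma}\label{Slice}
The bundle $T^{1,0}S := \pi(T^{1,0}X)$ is a strongly pseudoconvex CR structure of hypersurface type on $S$.
The $G$-equivariant $V$-valued $(0,j)$-forms on $GS$ correspond to the $\Gamma$-invariant $(0,j)$-forms on $S$ with values in $V^{K^0}$.
Under this correspondence, $\db$ becomes a $\Gamma$-invariant operator $\overline\partial_S + a$ of square zero, where $\overline\partial_S$ is the tangential operator of $S$ and $a$ is a $(0,1)$-form with values in $\mathrm{End}(V^{K^0})$.
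\end{lemma}
\begin{proof}
We work on the covering $\tilde X = G/K^0 \times S$ of $GS$, which has deck group $\Gamma$.
Since $\pi$ is injective on $D_s$, we have $T^{1,0}S \cap T^{0,1}S = 0$, and $K^0$ acts trivially on $T^{1,0}_sX \cong T^{1,0}_sS$.
Every section of $T^{1,0}S$ therefore has a unique $G$-invariant lift to a section of $T^{1,0}\tilde X$.
Brackets of lifts project to brackets.
This gives integrability, and it identifies the Levi forms of $S$ with those of the covectors vanishing on $D_s \oplus \g(s)$.

Restriction to $S$ identifies the $G$-equivariant forms on $\tilde X$ with all $V^{K^0}$-valued forms on $S$.
The operator induced by $\db$ has square zero and satisfies the Leibniz rule with respect to $\overline\partial_S$, so it has the stated form.
Finally, the forms which descend to $GS$ are the $\Gamma$-invariant ones.
\end{proof}

After replacing $\rho$ by the sum of $\rho$ and its dual, we may assume that $\|\rho(g)\| \to \infty$ as $g \to \infty$ in $G$.
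By a \textbf{tensor module} we mean a finite direct sum of tensor powers $(\C^k)^{\otimes j}$, $j \geq 0$, on which $H$ acts through $\rho$.
The following lemma is standard.

\begin{lemma}\label{Representations}
Let $K$ be a compact subgroup of $G$.
\begin{enumerate}
\item Every finite-dimensional complex $K$-representation is contained in a tensor module.
\item The functions $gK \mapsto \sigma(gv)$, where $V$ is a tensor module, $v \in V^K$ and $\sigma \in V^*$, form a dense subspace of $C^\infty(G/K)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The matrix coefficients of tensor modules are the polynomials in the entries of $\rho$.
Since $\rho$ embeds $G$ as a submanifold of the space of real matrices, they are dense in $C^\infty(G)$ by the Weierstrass theorem.
Averaging over $K$ from the right gives (2).
Their restrictions are dense in $C(K)$, so by Schur orthogonality every irreducible $K$-representation occurs in a tensor module. This gives (1).
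\end{proof}

We say that $u \in \E^0(V)$ is \textbf{admissible at $p$} if $\db u(p) = 0$.
The next lemma is the local construction of \cite{Boutet}, carried out on a slice.

\begin{lemma}\label{Formal}
After shrinking $S$, the following holds.
\begin{enumerate}
\item There is a $\Gamma$-invariant function $\psi$ on $S$ such that $\psi(p) = 0$, $\re \psi(s) \geq |s|^2$ and $\overline\partial_S \psi$ vanishes to infinite order at $p$.
\item Every $v \in V^K$ is the value at $p$ of an admissible map. Every $K$-equivariant linear map $b \colon \C T_pS / T^{0,1}_pS \to V$ is the differential of $u|_S$ at $p$ for an admissible $u$ with $u(p)=0$.
\item Every admissible map has the same $1$-jet at $p$ as a map $u \in \E^0_c(V)$ with support in $S/\Gamma$ for which $\db u$ vanishes to infinite order at $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the Frobenius theorem for formal power series, there are formal complex coordinates $\zeta_1,\dots,\zeta_n,z_1,\dots,z_{n+1}$ centred at $p$ in which $T^{0,1}S$ is spanned by the $\partial/\partial\zeta_j$.
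Since $(\overline\partial_S + a)^2=0$, there is a formal frame $(e_\mu)$ of $S \times V^{K^0}$ which is annihilated by $\overline\partial_S + a$.
By Borel's lemma we realise the $z_j$ and the $e_\mu$ as smooth objects which satisfy their equations to infinite order at $p$.

The map $z$ embeds a neighbourhood of $p$ as a real hypersurface of $\C^{n+1}$ which is strongly pseudoconvex at $0$.
A real multiple of its Levi polynomial has the properties in (1) except for invariance, and averaging over $\Gamma$ preserves them.

The differentials $d_pz_j$ span the annihilator of $T^{0,1}_pS$.
Hence the sections
\[
\sum_\mu \Big(c_\mu + \sum_j c_{\mu j}z_j\Big)e_\mu, \qquad c_\mu, c_{\mu j} \in \C,
\]
realise all $1$-jets at $p$ which are annihilated by $\overline\partial_S + a$.
These include jets with arbitrary value in $V^{K^0}$, and the jet with value $0$ and differential $b$.
Averaging over $\Gamma$ and multiplying by an invariant cut-off function gives (2) and (3).
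\end{proof}

\section{The Kohn Laplacian}\label{SectionKohn}

In this section we assume (A1)--(A4), fix a finite-dimensional $H$-representation $V$ and let $Q$ act on $L^2(Q)$ by left translation.
We first describe the CR maps which we are going to construct.
Let $\O(V)$ be the kernel of $\db$ in $\E^0(V)$, with the $C^\infty$-topology.

\begin{definition}
We denote by $\A(V) \subset \O(V)$ the linear span of the images of all continuous $Q$-equivariant linear maps $F \colon L^2(Q) \to \O(V)$.
\end{definition}

Each such $F$ defines a map $\Phi_F \colon X \to L^2(Q) \otimes V$ by
\begin{equation}\label{Kernel}
(F\varphi)(x) = \int_Q \varphi(q)\, \Phi_F(x)(q) \, dq.
\end{equation}
Since $F$ is continuous for all local $C^r$-norms, Taylor's formula shows that $\Phi_F$ is smooth.
It is a CR map, and the equivariance of $F$ gives $\Phi_F(hx)(q) = h \cdot \Phi_F(x)(h^{-1}q)$.
Thus $\Phi_F$ is $H$-equivariant.

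For the rest of the section let $n \geq 2$.
Since the action is proper, we can choose $H$-invariant metrics and connections on $TX$, $T^{0,1}X$ and $X \times V$.
They define $Q$-invariant norms $\|\cdot\|_{C^r}$, with suprema taken over all of $X$.
The quotient metric defines a $Q$-invariant measure $dy$ on $Y$, which on a slice is a constant multiple of the Riemannian volume.
Let $\L^j$ be the completion of $\E^j_c(V)$ in the resulting $L^2$-norm $\|\cdot\|$.
It is a unitary $Q$-representation.
Let $\vartheta$ be the formal adjoint of $\db$ and $\Box = \db\vartheta + \vartheta\db$ on $(0,1)$-forms.

On a strongly pseudoconvex CR manifold of hypersurface type with $n \geq 2$, Kohn's estimate
\[
\|\alpha\|^2_{W^{1/2}} \leq C\big(\|\db\alpha\|^2 + \|\vartheta\alpha\|^2 + \|\alpha\|^2\big)
\]
holds for $(0,1)$-forms with support in a fixed compact set.
It is stable under changes of $\db$ and $\vartheta$ by terms of order zero, so by Lemma \ref{Slice} it holds on our slices.
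We use the resulting local regularity theorem, see \cite{KN}, \cite[Section 5.4]{FK} and \cite[Chapter 8]{CS}.
If $\alpha \in L^2_{loc}$ and $\Box\alpha \in W^s_{loc}$ for an integer $s \geq 0$, then $\alpha \in W^{s+1}_{loc}$, and for $S' \Subset S'' \Subset S$
\begin{equation}\label{Regularity}
\|\alpha\|_{W^{s+1}(S')} \leq C\big(\|\Box\alpha\|_{W^s(S'')} + \|\alpha\|_{L^2(S'')}\big).
\end{equation}

Let $\overline\partial_0$ be the closure of $\db \colon \E^0_c(V) \to \L^1$ and let $\mathcal R$ be the closure of its range.
The operator $A := \overline\partial_0 \overline\partial_0^*$ is self-adjoint and non-negative, commutes with $Q$ and has kernel $\mathcal R^\perp$.
The elements of $\mathcal R$ are $\db$-closed as distributions, hence
\begin{equation}\label{BoxA}
A\alpha = \db\vartheta\alpha = \Box\alpha \qquad \text{for } \alpha \in \mathcal R \cap \mathrm{Dom}\, A.
\end{equation}
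For $0<\delta \leq 1$ let $E_\delta$ be the spectral projection of $A$ for the interval $(0,\delta]$.

Choose a continuous function $\chi \geq 0$ with compact support on $Y$ such that $\int_Q \chi(q^{-1}y)^2 dq = 1$ for all $y$. Then
\begin{equation}\label{Cutoff}
\|\alpha\|^2 = \int_Q \|\chi \cdot q^{-1}\alpha\|^2 \, dq \qquad \text{for } \alpha \in \L^1.
\end{equation}
We set $\tau(\delta) := \|\chi E_\delta\|^2_{\HS}$, where $\|\cdot\|_{\HS}$ is the Hilbert-Schmidt norm.
This is the von Neumann dimension of the image of $E_\delta$.

\begin{lemma}\label{SmallDimension}
We have $\tau(\delta) \to 0$ as $\delta \to 0$.
\end{lemma}
\begin{proof}
Let $\alpha$ be in the image of $E_1$.
By (\ref{BoxA}) we have $\|\Box^j\alpha\| \leq \|\alpha\|$ for all $j$.
By (\ref{Regularity}) and the Sobolev lemma, $\alpha$ is smooth and $|\alpha(x)| \leq C\|\alpha\|$ locally uniformly in $x$.
So the evaluation $\mathrm{ev}_x$ is a bounded operator of finite rank on the image of $E_1$.

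For an orthonormal basis $(\alpha_i)$ of the image of $E_\delta$, the function
\[
k_\delta(x) := \sum_i |\alpha_i(x)|^2 = \|E_\delta \, \mathrm{ev}_x^*\|_{\HS}^2
\]
is $G$-invariant and locally bounded, uniformly in $\delta$.
It tends to $0$ pointwise, because $E_\delta \to 0$ strongly.
Now $\tau(\delta) = \int_Y \chi^2 k_\delta \, dy$ and we apply dominated convergence.
\end{proof}

The next lemma is the place where unimodularity enters.
We write $|\Sigma|$ for the Haar measure of $\Sigma \subset Q$.

\begin{lemma}\label{Uncertainty}
Let $T \colon L^2(Q) \to \L^1$ be a bounded $Q$-equivariant operator with $T = E_\delta T$, and let $P$ be the orthogonal projection onto $(\ker T)^\perp$.
If $\varphi \in L^2(Q)$ vanishes outside a compact set $\Sigma$, then
\[
\|P\varphi\|^2 \leq \tau(\delta)\, |\Sigma| \, \|\varphi\|^2.
\]
\end{lemma}
\begin{proof}
The partial isometry $U$ in the polar decomposition of $T$ is equivariant and satisfies $U^*U = P$ and $U = E_\delta U$.
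For an orthonormal basis $(\beta_j)$ of $\L^1$, consider the function $\kappa := \sum_j |U^*(\chi\beta_j)|^2$ on $Q$.
For measurable $B \subset Q$ we have $\|\chi U 1_B\|^2_{\HS} = \int_B \kappa$.
In particular $\int_Q \kappa \leq \tau(\delta)$.
By (\ref{Cutoff}) and equivariance,
\[
\|U 1_\Sigma\|^2_{\HS} = \int_Q \|\chi U 1_{q^{-1}\Sigma}\|^2_{\HS} \, dq
= \int_Q \int_{q^{-1}\Sigma} \kappa(r) \, dr \, dq
= \int_Q \kappa(r) \, |\Sigma r^{-1}| \, dr.
\]
Since $Q$ is unimodular, $|\Sigma r^{-1}| = |\Sigma|$.
The claim follows from $\|P\varphi\| = \|U1_\Sigma \varphi\|$.
\end{proof}

For $u \in \E^j_c(V)$ with support in a compact set $B \subset Y$ and for $\varphi \in L^2(Q)$, define
\[
\varphi * u := \int_Q \varphi(q) \, qu \, dq.
\]
Because the action on $Y$ is proper and cocompact, the measure of $\{q \mid y \in qB\}$ is bounded by a constant $M_B$ which does not depend on $y$.
Therefore $\varphi * u \in \E^j(V)$, and the Cauchy-Schwarz inequality gives
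\begin{equation}\label{Convolution}
\|\varphi * u\|_{C^r} \leq M_B^{1/2}\|\varphi\|\,\|u\|_{C^r}, \qquad \|\varphi * u\| \leq M_B^{1/2}\|\varphi\|\,\|u\|.
\end{equation}
The map $\varphi \mapsto \varphi * u$ is $Q$-equivariant.
For $j=0$ we have $\db(\varphi * u) = \varphi * \db u$.
This form lies in $\mathcal R$, as one sees by approximating $\varphi$ by functions with compact support.

The following estimate replaces the closed range property.

\begin{proposition}\label{Estimate}
Let $\ell$ be a continuous linear functional on $C^\infty(X,V)$ which vanishes on $\A(V)$, and let $B \subset Y$ be compact.
Then there are $C$ and $r$ such that
\[
\Big(\int_Q |\ell(qu)|^2 \, dq\Big)^{1/2} \leq C \, \|\db u\|_{C^r}
\]
for all $u \in \E^0(V)$ with support in $B$.
\end{proposition}
\begin{proof}
Since $\ell$ has compact support, there is a compact set $\Sigma \subset Q$, independent of $u$, outside of which $\varphi_u(q) := \overline{\ell(qu)}$ vanishes.
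By Lemma \ref{SmallDimension} we can fix $\delta$ with $\tau(\delta)|\Sigma| \leq 1/2$.
Given $u$, let $P$ be the projection associated with the operator $T\varphi := E_\delta(\varphi * \db u)$ as in Lemma \ref{Uncertainty}.
Then
\begin{equation}\label{Half}
\langle (1-P)\varphi_u, \varphi_u \rangle \geq \tfrac12 \|\varphi_u\|^2.
\end{equation}

Let $\varphi \in L^2(Q)$.
The form $\beta := ((1-P)\varphi) * \db u$ is smooth, lies in $\mathcal R$ and satisfies $E_\delta\beta = 0$.
Hence there is a unique $\alpha_\varphi \in \mathcal R \cap \mathrm{Dom}\, A$ with $A\alpha_\varphi = \beta$, and $\|\alpha_\varphi\| \leq \delta^{-1}\|\beta\|$.
By (\ref{Regularity}), (\ref{BoxA}) and (\ref{Convolution}), the form $\alpha_\varphi$ is smooth.
Moreover, for every continuous seminorm $\mathsf p$ on $C^\infty(X,V)$ there are $C$ and $r$, independent of $u$ and $\varphi$, with
\begin{equation}\label{Correction}
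\mathsf p(\vartheta\alpha_\varphi) \leq C \, \|\db u\|_{C^r} \|\varphi\|.
\end{equation}
Since $\db\vartheta\alpha_\varphi = \beta$, the formula
\[
F\varphi := ((1-P)\varphi) * u - \vartheta\alpha_\varphi
\]
defines a continuous $Q$-equivariant linear map $F \colon L^2(Q) \to \O(V)$.
Thus $\ell(F\varphi_u) = 0$, which means that $\langle (1-P)\varphi_u, \varphi_u \rangle = \ell(\vartheta\alpha_{\varphi_u})$.
Now (\ref{Half}) and (\ref{Correction}) with $\mathsf p = |\ell|$ give $\|\varphi_u\| \leq 2C\|\db u\|_{C^r}$.
\end{proof}

\begin{corollary}\label{Peak}
Let $\ell$ be as in Proposition \ref{Estimate}, and let $\psi$ and $u$ be as in Lemma \ref{Formal} (1) and (3).
Extend $\psi$ to a $G$-invariant function on $GS$ and set $u_\lambda := e^{-\lambda\psi}u$.
Then $\ell(u_\lambda) \to 0$ as $\lambda \to \infty$.
\end{corollary}
\begin{proof}
We have $\|u_\lambda\|_{C^r} = O(\lambda^r)$.
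Since $|s|^{2N}e^{-\lambda|s|^2} = O(\lambda^{-N})$ uniformly in $s$, we also have $\|\db u_\lambda\|_{C^r} = O(\lambda^{-N})$ for all $r$ and $N$.
Hence the function $q \mapsto \ell(qu_\lambda)$ has $L^2$-norm $O(\lambda^{-N})$ for all $N$.
Near the identity its first derivatives are $O(\lambda^b)$ for some $b$.
Averaging over the ball of radius $\lambda^{-b-1}$ around the identity gives $\ell(u_\lambda) = O(\lambda^{-1})$.
\end{proof}

\section{Equivariant Embeddings}\label{SectionEquivariant}

We first show that the spaces $\A(V)$ are large.

\begin{proposition}\label{ManyFunctions}
Assume (A1)--(A5).
\begin{enumerate}
\item Let $V$ be a finite-dimensional $H$-representation. If $u \in \E^0(V)$ is admissible at $p$, then some element of $\A(V)$ has the same $1$-jet at $p$ as $u$.
\item Let $\nu$ be a complex measure with compact support on $X$ such that $\int f \, d\nu = 0$ for all tensor modules $V$ and all $f \in \A(V)$. Then $\nu$ has no atoms.
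\end{enumerate}
\end{proposition}
\begin{proof}
We begin with the case $n \geq 2$.

For (1), let $\ell$ be a linear functional on the $1$-jets at $p$ which vanishes on $\A(V)$.
We have to show that $\ell(u)=0$ for all admissible $u$, and may assume that $u$ is as in Lemma \ref{Formal} (3).
If $u(p) = 0$, then $u$ and $u_\lambda$ have the same $1$-jet at $p$, and Corollary \ref{Peak} gives $\ell(u) = 0$.
In general $u_\lambda - u$ is admissible and vanishes at $p$.
Hence $\ell(u) = \ell(u_\lambda) \to 0$.

For (2), let $p \in X$, $K = G_p$, let $V$ be a tensor module, $v \in V^K$ and $\sigma \in V^*$.
Choose $u$ as in Lemma \ref{Formal} (3) with $u(p) = v$.
The maps $u_\lambda$ are bounded on the support of $\nu$, equal $u$ on $Gp$ and tend to $0$ elsewhere.
Corollary \ref{Peak} for $\ell(f) = \int \sigma(f) \, d\nu$ gives
\[
\int_{Gp} \sigma(gv) \, d\nu(gp) = 0.
\]
By Lemma \ref{Representations} (2), the restriction of $\nu$ to $Gp$ is zero.

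We now reduce the case $n=1$ to the case $n=2$.
Let $N = \C \times \R$ be the Heisenberg group with product $(a,s)(w,t) = (a+w,s+t+2\im(a\overline w))$.
The vector field $\partial_{\overline w} - iw\partial_t$ spans a left invariant CR structure $T^{0,1}N$.
A covector which vanishes on it and is positive on $\partial_t$ has positive Levi form.
Let $\xi$ be as in (A5), with vector field $\xi_X$.
As $X$ is connected, we can choose the sign of $\xi$ such that every covector $\alpha$ which vanishes on $D_x \oplus \g(x)$ and has $\alpha(\xi_X)>0$ has positive Levi form.
Set
\[
X' := X \times N, \qquad H' := H \times N, \qquad G' := \{ (g\exp(t\xi),(0,-t)) \mid g \in G,\ t \in \R\}.
\]
The action of $H'$ on $X'$ is proper and cocompact.
By (A5), $G'$ is a closed normal subgroup whose action is transversal of codimension one.
A covector $(\alpha,\beta)$ which vanishes on the $G'$-orbit satisfies $\alpha(\xi_X) = \beta(\partial_t)$, so $X'$ is strongly pseudoconvex with respect to $G'$.
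The sum of $\rho$ and the representation of $N$ by unipotent $3 \times 3$ matrices satisfies (A3), and its tensor modules restrict to tensor modules of $H$.
Finally, $Q' = H'/G'$ is the quotient of $Q \times N$ by a closed central subgroup, so it is unimodular.
Hence (1) and (2) hold for $X'$.

The map $Q \times \C \to Q'$, $(q,w) \mapsto [q,(w,0)]$, is a $Q$-equivariant diffeomorphism.
It identifies $L^2(Q')$ with $L^2(Q) \otimes L^2(\C)$, where $Q$ acts on the first factor.
We identify $X$ with $X \times \{(0,0)\}$.
If $F'$ is one of the maps defining $\A(V)$ for $X'$ and $b \in L^2(\C)$, then $\varphi \mapsto F'(\varphi \otimes b)|_X$ is one of the maps defining $\A(V)$ for $X$.
So the space $\A(V)$ of $X'$ restricts into the closure of the space $\A(V)$ of $X$.
This proves (2) for $X$.
It also proves (1), because a map $u$ which is admissible at $p$ has the $G'$-equivariant extension
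\[
(x,(w,t)) \mapsto \exp(-t\xi) \cdot u(\exp(t\xi)x),
\]
which is admissible at $(p,(0,0))$.
\end{proof}

We can now prove the equivariant embedding theorem.

\begin{theorem}\label{EquivariantEmbedding}
Assume (A1)--(A5).
Then there are a tensor module $V$ and an $H$-equivariant CR embedding $\Phi \colon X \to L^2(Q) \otimes V$.
If $Q$ is compact, then $\Phi$ can be chosen with values in a finite-dimensional subrepresentation.
\end{theorem}
\begin{proof}
Let $\A$ be the union of the spaces $\A(V)$ over all tensor modules.
We claim that the following holds at every $p \in X$.
\begin{enumerate}
\item[(i)] If $Z \in \C T_pX$ and $Zf = 0$ for all $f \in \A$, then $Z \in T^{0,1}_pX$.
\item[(ii)] There is $f \in \A(\C)$ with $f(p) \neq 0$, where $\C$ is the trivial representation.
\item[(iii)] There are $f \in \A$ and $c>0$ with $|f(gy)| \geq c\|\rho(g)\|^2$ for all $g \in G$ and all $y$ near $p$. Here $|\cdot|$ is a fixed norm on the target of $f$.
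\end{enumerate}
Let $K = G_p$.
By Proposition \ref{ManyFunctions} (1), the vector $Z$ in (i) annihilates all admissible maps into tensor modules.
By Lemma \ref{Representations} (1) we can choose the map $b$ in Lemma \ref{Formal} (2) to be injective.
The corresponding $u$ vanishes on $Gp$, so $0 = Zu = b(\pi Z)$ and $\pi Z \in T^{0,1}_pS$.
After subtracting an element of $T^{0,1}_pX$, we may assume that $Z$ is tangent to $Gp \cong G/K$.
Then $Z$ annihilates all maps $gK \mapsto gv$ with $v \in V^K$, and Lemma \ref{Representations} (2) gives $Z=0$.

Claim (ii) holds because constants are admissible.
For (iii), let $V = \C^k \otimes \C^k$ be the space of matrices with the action $h \cdot M = \rho(h)M\rho(h)^t$.
The matrix $v = \int_K \rho(g)\rho(g)^t dg$ is positive definite and $K$-fixed, so there is $f \in \A(V)$ with $f(p) = v$.
For $y$ near $p$ we obtain $\re\tr(\rho(g)f(y)\rho(g)^t) \geq c'\|\rho(g)\|^2$ with $c'>0$. This proves (iii).

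Let $B \subset X$ be compact with $HB = X$.
The three conditions are open, so finitely many elements of $\A$ suffice to satisfy them at all points of $B$.
These lie in the span of the images of finitely many maps $F$.
Let $\Phi$ be the direct sum of the corresponding maps $\Phi_F$ from (\ref{Kernel}).
Each of the chosen elements of $\A$ is the composition of $\Phi$ with a bounded linear map.
By (i) and equivariance, $\Phi$ satisfies (\ref{CRImmersion}) on $X$.

We show that $\Phi$ is proper.
Let $h_j \in H$ and let $x_j \to x$ in $B$ such that $\Phi(h_jx_j)$ converges.
Let $q_j$ be the class of $h_j$ in $Q$.
By (ii), $\Phi$ has a component $\Phi_0 \colon X \to L^2(Q)$ with $\Phi_0(x) \neq 0$.
The norm of $\Phi_0(h_jx_j) = q_j\Phi_0(x_j)$ tends to $\|\Phi_0(x)\|$.
If $q_j \to \infty$, this sequence would tend weakly to $0$, which contradicts its convergence in norm.
After passing to a subsequence, we can therefore write $h_j = k_jg_j$ with $g_j \in G$ and a convergent sequence $k_j \in H$.
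Then $\Phi(g_jx_j)$ is bounded, and (iii) shows that $\rho(g_j)$ is bounded.
Hence $h_j$ has a convergent subsequence.

Since $\Phi$ is proper and locally injective, the set
\[
\{(x,y) \in B \times X \mid x \neq y,\ \Phi(x) = \Phi(y)\}
\]
is compact.
By Proposition \ref{ManyFunctions} (2) for the difference of two Dirac measures, each of its pairs is separated by some $\Phi_F$.
Adding finitely many of these to $\Phi$ makes it injective.

If $Q$ is compact, we use only maps $F$ which factor through the projection of $L^2(Q)$ onto a finite sum of isotypical components.
For these, $\Phi_F$ takes values in a finite-dimensional subrepresentation.
By the Peter-Weyl theorem their images span a dense subspace of $\A(V)$, so Proposition \ref{ManyFunctions} and the argument above remain valid.
\end{proof}

\begin{corollary}\label{Linear}
Let $X$ be connected with $n \geq 2$.
Assume that $G$ acts effectively, properly and cocompactly on $X$ by CR automorphisms, that the action is transversal of codimension one and that $X$ is strongly pseudoconvex with respect to $G$.
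Then $X$ has an equivariant CR embedding into a finite-dimensional $G$-representation if and only if $G$ is isomorphic to a closed subgroup of some $GL_k(\R)$.
\end{corollary}
\begin{proof}
One direction is Theorem \ref{EquivariantEmbedding} with $H=G$.
Conversely, let $\Phi \colon X \to V$ be such an embedding.
Then $G \to GL(V)$ is injective.
If a sequence $g_j$ converges in $GL(V)$, then $\Phi(g_jx)$ converges, so a subsequence of $g_j$ converges in $G$.
\end{proof}

\section{Embeddings into Euclidean Space}\label{SectionEuclidean}

We continue to assume (A1)--(A5).
To pass to $\C^N$ we have to construct a proper CR map.
The use of high powers in the next lemma goes back to Bishop \cite{Bishop}.

\begin{lemma}\label{Shell}
Let $K$ and $L$ be disjoint compact subsets of $X$, let $r \in \mathbb N$ and $\varepsilon,R>0$.
Then there is a CR map $f \colon X \to \C^{n+d}$ with $\|f\|_{C^r(K)} < \varepsilon$ and $|f|>R$ on $L$.
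\end{lemma}
\begin{proof}
Let $K'$ be a compact neighbourhood of $K$ which is disjoint from $L$, and let $p \in L$.
If $|f(p)| \leq \sup_{K'}|f|$ held for all CR functions $f$, the Hahn-Banach theorem would give a measure $\nu$ on $K'$ such that $\delta_p - \nu$ annihilates all CR functions.
This contradicts Proposition \ref{ManyFunctions} (2).
Taking multiples and powers and using compactness, we find CR functions $f_1,\dots,f_m$ with $|f_i| \leq 1/2$ on $K'$ and $\max_i |f_i| \geq 2$ on a compact neighbourhood $L'$ of $L$.

Set $f^{(j)} := (f_1^j,\dots,f_m^j)$ and $a_j := f^{(j)}/|f^{(j)}|$ on $L'$.
Then $|da_j| \leq Cj$, where $C$ denotes constants independent of $j$.
Let $e = 2n+d$ and $t = j^{-e-1}$.
There is a subset $L_j$ of $L$ with at most $C(j/t)^e$ points such that every point of $a_j(L)$ has distance at most $t$ from $a_j(L_j)$.

Choose a linear map $M \colon \C^m \to \C^{n+d}$ of norm at most $1$ uniformly at random.
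For a unit vector $a$, the probability of $|Ma| \leq 2t$ is at most $Ct^{2(n+d)}$.
So the probability that this occurs for some $a \in a_j(L_j)$ is at most $Cj^et^d \leq C/j$.
For large $j$ we thus find $M$ with $|Ma_j| \geq t$ on $L$.
The map $f = Mf^{(j)}$ satisfies $|f| \geq 2^jj^{-e-1}$ on $L$ and $\|f\|_{C^r(K)} \leq Cj^r2^{-j}$.
\end{proof}

\begin{theorem}\label{EuclideanEmbedding}
Assume (A1)--(A5). Then there is a CR embedding $X \to \C^{2(n+d)}$.
\end{theorem}
\begin{proof}
Let $\Phi \colon X \to \mathcal H$ be the embedding into a Hilbert space from Theorem \ref{EquivariantEmbedding} and let $N = 2(n+d)$.
Choose a proper continuous function $\sigma \colon X \to [0,\infty)$ and set $K_j = \{\sigma \leq j-1\}$ and $L_j = \{j \leq \sigma \leq j+1\}$.
By Lemma \ref{Shell} we inductively find CR maps $f_j \colon X \to \C^{n+d}$, $j \geq 0$, with
\[
\|f_j\|_{C^j(K_j)} < 2^{-j} \qquad \text{and} \qquad |f_j| > j+1+\|\Phi\| + \sum_{i<j}|f_i| \quad \text{on } L_j.
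\]
Then $f := (\sum_j f_{2j}, \sum_j f_{2j+1})$ is a CR map into $\C^N$.
Since $L_j \subset K_i$ for $i \geq j+2$, we have $|f| \geq j + \|\Phi\|$ on $L_j$.
Hence $f + M\Phi$ is proper for every linear map $M \colon \mathcal H \to \C^N$ of norm at most $1$.

It remains to choose $M$.
Let $W$ be the disjoint union of $\{(x,y) \in X \times X \mid x \neq y\}$ and the unit sphere bundle of $\C TX/T^{0,1}X$.
These manifolds have dimensions $4n+2d$ and $4n+3d-1$, both smaller than $2N$.
Define $\hat\Phi$ on $W$ by $\hat\Phi(x,y) = \Phi(x)-\Phi(y)$ and $\hat\Phi(Z) = Z\Phi$, and define $\hat f$ in the same way.
The map $\hat\Phi$ has no zeros, and we need that $\hat f + M\hat\Phi$ has none.

For a compact set $W_0 \subset W$, the set of $M$ for which there is no zero on $W_0$ is open.
It is also dense.
Indeed, there is a bounded linear map $\Pi \colon \mathcal H \to \C^m$ with $\Pi\hat\Phi \neq 0$ near $W_0$.
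For fixed $M$, the map $(M',w) \mapsto \hat f(w) + (M+M'\Pi)\hat\Phi(w)$ is then a submersion for $w$ near $W_0$.
Its zero set has smaller dimension than the space of matrices $M'$, so for almost every $M'$ there is no zero on $W_0$.
Baire's theorem now gives the required $M$ of norm at most $1$.
\end{proof}

\begin{theorem}\label{Hypersurface}
Let $X$ be a connected strongly pseudoconvex CR manifold of hypersurface type and dimension $2n+1 \geq 5$.
Assume that a unimodular Lie group $H$ acts properly on $X$ by CR automorphisms and that $X/H$ is compact.
Then there are an $H$-equivariant CR embedding $X \to L^2(H)^m$ for some $m$ and a CR embedding $X \to \C^{2n+2}$.
\end{theorem}
\begin{proof}
Apply Theorems \ref{EquivariantEmbedding} and \ref{EuclideanEmbedding} with trivial $G$ and trivial $\rho$.
All tensor modules are then trivial representations.
\end{proof}

\section{Non-Unimodular Groups}\label{SectionExamples}

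We finally show that (A4) cannot be omitted.
The example is a homogeneous spherical CR manifold. Such manifolds were studied by Burns and Shnider \cite{BS}.

Let $n \geq 2$ and identify the Heisenberg group with $\{(z,w) \in \C^n \times \C \mid \im w = |z|^2\}$.
Let $N$ be the normal subgroup given by $\im z_1 = \im z_2 = 0$ and let $X_0$ be its complement.
Translations by $N$, the dilations $(z,w) \mapsto (tz,t^2w)$ and the real rotations of $(z_1,z_2)$ generate a solvable group
\[
H_0 = N \rtimes (\R_{>0} \times SO(2)),
\]
which acts simply transitively on $X_0$ and is not unimodular.
The manifold $X_0$ is diffeomorphic to $(\R^2 \setminus \{0\}) \times \R^{2n-1}$.
Let $X$ be its connected double covering.
The connected double covering of $H_0$ acts simply transitively on $X$.

We use the following theorem of Lupacciolu \cite{Lupacciolu}.
If $B \subset \C^2$ is a ball and $\gamma \subset \partial B$ is a polynomially convex compact set with connected complement in $\partial B$, then every smooth CR function on $\partial B \setminus \gamma$ extends to a continuous function on $\overline B \setminus \gamma$ which is holomorphic on $B$.

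\begin{proposition}\label{Counterexample}
For every $n \geq 2$ there is a strongly pseudoconvex CR manifold of hypersurface type and dimension $2n+1$ with a simply transitive CR action of a solvable Lie group whose CR functions do not separate points.
\end{proposition}
\begin{proof}
We show that every CR function on the manifold $X$ above descends to $X_0$.
It suffices to show that a CR function $f$ which is odd under the deck transformation vanishes.

Every non-empty fibre of the map $(z_3,\dots,z_n,w)$ on $X_0$ has the form $\partial B \setminus \gamma$.
Here $B \subset \C^2$ is a ball of some radius $r$ around $0$, and $\gamma = \partial B \cap \R^2$ is a polynomially convex circle.
The fibre contains the loop $t \mapsto (ir\cos t, ir\sin t)$, so the covering is non-trivial over it.
The function $f^2$ descends to $\partial B \setminus \gamma$ and extends to a holomorphic function $F$ on $B$.
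Suppose that $F \not\equiv 0$.

By Lewy's extension theorem, the two local branches of $f$ near a point of $\partial B \setminus \gamma$ extend holomorphically to the inner side, and $F$ is their square.
Let $C$ be the union of the components of $\{F=0\}$ of odd multiplicity.
Then $\overline C \cap \partial B \subset \gamma$.
By the maximum principle, $\im z_1$ and $\im z_2$ vanish on $C$, so the curve $C$ is empty.
Thus $F$ has a holomorphic square root on $B$.
Near each point of $\partial B \setminus \gamma$, this root is the extension of exactly one branch of $f$.
This defines a section of the covering over the fibre, which is a contradiction.
Hence $F \equiv 0$, and $f$ vanishes over every fibre.
\end{proof}

\begin{remark}
The same manifold with the trivial group shows that $X/H$ has to be compact.
Rossi's example \cite{Rossi} shows that (A5) is needed.
By the compact homogeneous examples of Kaup and Zaitsev \cite{KZ}, condition (A2) cannot be weakened to the existence of some definite Levi form at each point.
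\end{remark}

\end{document}
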